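\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Marg}{\operatorname{Marg}}
\newcommand{\cen}{\operatorname{cen}}
\newcommand{\Conv}{\mathcal{C}}

\title{Lipschitz Extension and Margulis Constants\\
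without Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Hadamard manifold, and more generally every complete $\CAT(0)$ space of finite dimension, is an absolute Lipschitz retract. The constant is explicit and depends only on the dimension, and the extensions are equivariant. As a consequence, the Margulis constant of a finite symmetric set of isometries is comparable to its asymptotic displacement, with no lower curvature bound, hyperbolicity or discreteness assumption. We also deduce that Margulis properties can be transplanted from asymptotic data alone, and that the marked length spectrum of a closed negatively curved manifold controls its volume up to a dimensional factor.
\end{abstract}

\tableofcontents

\section{Introduction}

The Margulis Lemma says that a discrete group of isometries of a Hadamard manifold with $-1\le K\le 0$ is virtually nilpotent as soon as its generators move some point very little. The quantity it involves is what Besson, Courtois, Gallot and Sambusetti \cite{BCGS} call the \emph{Margulis constant} of a finite set $S$ of isometries of a metric space $X$,
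$$L^*(S)=\inf_{x\in X}\ \max_{s\in S}\ d(x,sx)\,.$$
Arguments based on growth or entropy see a different quantity, the \emph{asymptotic displacement}
$$\ell(S)=\lim_{k\to+\infty}\ \frac1k\ \max_{\g\in S^k}\ d(x,\g x)\,,$$
which does not depend on $x$. One always has $\ell(S)\le L^*(S)$. A reverse inequality has to produce an almost fixed point out of information on very long words.

In a $\delta$-hyperbolic space such an inequality holds above the scale $\delta$. It is shown in \cite[Section 4.3]{BCGS} that a symmetric set with $L^*(S)\ge\frac{31}{2}\delta$ has in $S^3$ an element of translation length at least $\delta$. Breuillard and Fujiwara \cite[Theorem 1.4]{BF} prove that $\ell(S)\ge L^*(S)-K\delta$, with $K$ universal. In nonpositive curvature they obtain $\ell(S)\ge c(X)\min\big(L^*(S),L^*(S)^2\big)$ for symmetric spaces \cite[Proposition 1.8]{BF}. In a general $\CAT(0)$ space their lower bound for the displacement of $S^k$ is only of order $\sqrt k$ \cite[Lemma 1.7]{BF}.

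The aim of \cite{BCGS} is to free estimates of this kind from curvature bounds. We show that in nonpositive curvature the dimension alone is enough. Throughout, a \emph{Hadamard space} is a complete $\CAT(0)$ space; it need not be locally compact or geodesically complete. Its \emph{dimension} is the supremum of the topological dimensions of its compact subsets. We set
$$C_n=\big(12(n+1)\big)^{60(n+1)}.$$

\begin{theorem}\label{intro:displacement}
For every Hadamard space $X$ of dimension at most $n$ and every finite symmetric set $S$ of isometries of $X$,
$$\ell(S)\ \le\ L^*(S)\ \le\ C_n\,\ell(S)\,.$$
\end{theorem}

For the qualitative question of when orbits can escape sublinearly, see the theorem of Izeki \cite{Iz} on random walks.

Theorem \ref{intro:displacement} is an equivariant form of the Lipschitz extension problem: one has to replace the orbit map, which has a small Lipschitz constant at large scale, by a map which has one at every scale. Recall that $X$ is an \emph{absolute Lipschitz retract} if Lipschitz maps into $X$ extend from any subset of any metric space, their constant being multiplied by a bounded factor. Our main result is the following.

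\begin{theorem}\label{intro:extension}
Let $X$ be a Hadamard space of dimension at most $n$. For every metric space $Y$ and every nonempty $A\subset Y$, every $\lambda$-Lipschitz map $\varphi:A\to X$ extends to a $C_n\lambda$-Lipschitz map $\Phi:Y\to X$.

If a group acts by isometries on $Y$ and on $X$, if $A$ is invariant and if $\varphi$ is equivariant, then $\Phi$ can be chosen equivariant.
\end{theorem}

Let us recall what was known. Lang and Schroeder \cite{LS} extended Kirszbraun's theorem to Hadamard targets, under a lower curvature bound on the \emph{source}. For arbitrary sources, Lang, Pavlovi\'c and Schroeder \cite{LPS} proved the extension property for Hadamard manifolds which have pinched negative curvature, or are homogeneous, or have dimension $2$, and for certain classes of singular spaces. Lang and Schlichenmaier \cite{LSc} proved it for Hadamard spaces of finite Nagata dimension. J\o rgensen and Lang \cite{JL} deduced it for Hadamard manifolds of dimension $3$. To our knowledge it was open whether every Hadamard manifold of dimension $n\ge4$ is an absolute Lipschitz retract, even with a constant depending on the manifold.

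Theorem \ref{intro:extension} cannot be reduced to \cite{LSc}, because a Hadamard space of dimension $2$ may have infinite Nagata dimension (Example \ref{kondo}). Its hypothesis is also necessary (Proposition \ref{converse}), so that we obtain a characterization.

\begin{corollary}\label{intro:characterization}
A Hadamard space is an absolute Lipschitz retract if and only if its dimension is finite.
\end{corollary}

In \cite[Section 6]{BCGS}, Margulis properties are carried from one action of a group to another. Our method does this too. Given isometric actions of a group $\Gamma$ on metric spaces $Y$ and $X$, define the \emph{asymptotic dilation}
\begin{equation}\label{defdil}
\Dil(Y,X)=\inf\Big\{\lambda>0\ :\ \sup_{\g\in\Gamma}\big(d(x,\g x)-\lambda\, d(y,\g y)\big)<+\infty\Big\}\,.
\end{equation}
It does not depend on the points $x\in X$ and $y\in Y$. No equivariant map $Y\to X$ has a Lipschitz constant smaller than $\Dil(Y,X)$.

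\begin{theorem}\label{intro:transplant}
Let $\Gamma$ act by isometries on a metric space $Y$ and on a Hadamard space $X$ of dimension at most $n$. For every $\lambda>\Dil(Y,X)$ there is an equivariant $C_n\lambda$-Lipschitz map from $Y$ to $X$.
\end{theorem}

Results relating the best Lipschitz constant to the stretching of long curves go back to Thurston \cite{Th} for hyperbolic surfaces and to Gu\'eritaud and Kassel \cite{GK} for hyperbolic manifolds. Theirs are sharp, but rely on constant curvature.

Our last statement concerns volumes. It has been conjectured that an inequality between the marked length spectra of two negatively curved metrics implies the same inequality between their volumes. This was proved for surfaces by Croke and Dairbekov \cite{CD}, and for nearby metrics by Guillarmou and Lefeuvre \cite{GL}. When the shorter metric is locally symmetric it follows from \cite{BCG}. We obtain it in general up to a dimensional factor.

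\begin{corollary}\label{intro:volume}
Let $(M,g_0)$ be a closed $n$-manifold of negative curvature and let $g$ be any Riemannian metric on $M$. Assume that, in every free homotopy class, the shortest $g$-length is at least the shortest $g_0$-length. Then
$$\Vol(M,g)\ \ge\ C_n^{-n}\,\Vol(M,g_0)\,.$$
\end{corollary}

All these results come from one construction. To each convex function which is at bounded distance from a distance function we assign a \emph{centre}, which is Lipschitz for the uniform norm (Theorem \ref{centre}). A minimum point would not do, since the function may have a long and nearly flat valley. We therefore add a second convex function, which measures the distance to the far ends of the valley, and we iterate. Each step either creates a sharp minimum or produces a new direction, almost orthogonal to all the earlier ones. Jung's inequality bounds the number of such directions.

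Section \ref{notations} collects the facts on Hadamard spaces that we use. Section \ref{sec:centre} constructs the centre. In Section \ref{sec:transplant} we deduce Theorems \ref{intro:displacement}, \ref{intro:extension} and \ref{intro:transplant}. Section \ref{sec:applications} contains the applications to manifolds. Section \ref{sec:examples} discusses the hypotheses and the limits of the results.

\section{Basic definitions and notations}\label{notations}

\emph{In this section $(X,d)$ is a Hadamard space. General references are \cite{BH} and \cite{Ba}.}

\medskip
Let $x_t$ be the point of the geodesic $[x_0,x_1]$ at distance $t\,d(x_0,x_1)$ from $x_0$. For every $z\in X$ and $t\in[0,1]$,
\begin{equation}\label{cat0}
d(z,x_t)^2\le(1-t)\,d(z,x_0)^2+t\,d(z,x_1)^2-t(1-t)\,d(x_0,x_1)^2 .
\end{equation}
The functions $d_z=d(z,\cdot)$ are convex. The projection onto a nonempty closed convex subset is $1$-Lipschitz. A decreasing sequence of nonempty, bounded, closed, convex subsets has nonempty intersection. Hence a continuous convex function with bounded sublevel sets attains its minimum.

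For $\kappa>0$, we say that $u:X\to\R$ is \emph{$\kappa$-convex} if
$$u(x_t)\le(1-t)\,u(x_0)+t\,u(x_1)-\kappa\, t(1-t)\,d(x_0,x_1)^2$$
along every geodesic. The following lemma is classical.

\begin{lemma}\label{strong}
A continuous $\kappa$-convex function $u$ which is bounded below has a unique minimum point $p$, and $u(z)\ge u(p)+\kappa\, d(p,z)^2$ for every $z\in X$.
\end{lemma}

\begin{proof}
The case $t=1/2$ shows that minimizing sequences are Cauchy, so that $p$ exists and is unique. Along $[p,z]$ we have $u(p)\le(1-t)u(p)+tu(z)-\kappa t(1-t)d(p,z)^2$. Subtract $u(p)$, divide by $t$ and let $t\to0$.
\end{proof}

We use this lemma in two ways.

\smallskip
\emph{Circumcentres.} Let $W\subset X$ be bounded and nonempty. The function $\sup_{w\in W}d_w^2$ is $1$-convex by \eqref{cat0}. Its minimum point $c$ is the circumcentre of $W$, its minimum value is $\rad(W)^2$, and
\begin{equation}\label{circum}
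\sup_{w\in W}d(z,w)^2\ \ge\ \rad(W)^2+d(c,z)^2\qquad\text{for every }z\in X.
\end{equation}
The point $c$ lies in every closed convex set containing $W$, as one sees by projecting onto that set.

\smallskip
\emph{Resolvents.} Let $F$ be convex, continuous and bounded below, and let $s>0$. We denote by $J_s(p)$ the minimum point of $F+\frac1{2s}d_p^2$. This is the resolvent of Jost and Mayer, see \cite[Chapter 2]{Ba}. Lemma \ref{strong} gives, for $p'=J_s(p)$ and every $z\in X$,
\begin{equation}\label{resolvent}
F(p')+\frac{d(p,p')^2}{2s}+\frac{d(p',z)^2}{2s}\ \le\ F(z)+\frac{d(p,z)^2}{2s}\,.
\end{equation}

The dimension will enter only through Jung's inequality. We allow an additive error in it, since this does not lengthen the proof.

\begin{defi}\label{jung}
Let $n\ge1$ be an integer and $\delta\ge0$. The space $X$ satisfies \emph{condition $J(n,\delta)$} if every nonempty finite subset $W\subset X$ verifies
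$$\rad(W)\ \le\ \sqrt{\frac{n}{2(n+1)}}\ \diam(W)+\delta\,.$$
\end{defi}

\begin{theorem}[Caprace and Lytchak {\cite[Theorem 1.3]{CL}}, extending \cite{LSj}]\label{CL}
A Hadamard space has dimension at most $n$ if and only if it satisfies $J(n,0)$.
\end{theorem}

\begin{defi}\label{critical}
Let $\sigma\ge0$. A point $y$ is \emph{$\sigma$-critical} for a function $u:X\to\R$ if $u(w)\ge u(y)-\sigma\, d(y,w)$ for every $w\in X$.
\end{defi}

Finally, $\Conv(X)$ denotes the set of convex $1$-Lipschitz functions $f:X\to\R$ such that $f-d_o$ is bounded for one, hence every, point $o\in X$. We endow it with the distance $\|f-f'\|=\sup_X|f-f'|$.

\section{A Lipschitz centre for convex functions}\label{sec:centre}

\emph{In this section $X$ is a Hadamard space which satisfies $J(n,\delta)$. We fix the constants}
\begin{equation}\label{constants}
N=n+1,\qquad m=12N,\qquad \sigma=\frac1{60N^2},\qquad \e=\frac{\sigma^2}{4m}=\frac1{172800\,N^5}\,.
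\end{equation}

\begin{theorem}\label{centre}
There is a map $\cen:\Conv(X)\to X$ such that
\begin{itemize}
\item[(i)] $\cen(d_x)=x$ for every $x\in X$;
\item[(ii)] $\cen(f\circ\g^{-1})=\g\cen(f)$ for every isometry $\g$ of $X$;
\item[(iii)] $d\big(\cen(f),\cen(f')\big)\le C_n\,\|f-f'\|+(15N)^4\,\delta$ for all $f,f'\in\Conv(X)$;
\item[(iv)] $\cen(f)$ is $\sigma$-critical for $f$.
\end{itemize}
\end{theorem}

\subsection{Construction of the centre}

Given $f\in\Conv(X)$, put $f_1=F_1=f$ and, for $1\le j<m$,
\begin{equation}\label{recursion}
f_{j+1}(w)=\sup_{z\in X}\Big(d(w,z)-\frac{F_j(z)}{\e}\Big),\qquad F_{j+1}=F_j+f_{j+1}\,.
\end{equation}

We check by induction that each $f_j$ belongs to $\Conv(X)$. If $f_1,\dots,f_j$ do, then $F_j-j\,d_o$ is bounded. As $\e\le1$, the function $d_o-F_j/\e$ is bounded above, and so is $f_{j+1}-d_o$. Taking $z=o$ shows that $f_{j+1}-d_o$ is bounded below. Finally, $f_{j+1}$ is convex and $1$-Lipschitz, being a finite-valued supremum of such functions.

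The function $F_m=f_1+\dots+f_m$ is convex and continuous, with bounded sublevel sets. Its minimum points thus form a nonempty, bounded, closed, convex set. We define $\cen(f)$ to be the circumcentre of this set. It is itself a minimum point of $F_m$.

The main step is to show that this minimum is sharp.

\begin{prop}\label{sharp}
If $y$ is a minimum point of $F_m$ then, for every $w\in X$,
$$F_m(w)-F_m(y)\ \ge\ \frac12\,d(y,w)-24000\,N^4\,\delta\,.$$
\end{prop}

\subsection{A minimum of the sum is almost critical for each term}

At a minimum of a sum of convex functions, the slopes of the terms may be large and cancel each other. This does not happen for the sum $F_m$. The reason is that decreasing $F_j$ by its resolvent hardly increases $f_{j+1}$.

\begin{lemma}\label{descent}
Let $1\le j<m$ and let $J_s$ be the resolvent of $F_j$. For every $p\in X$ and $s>0$,
$$f_{j+1}\big(J_s(p)\big)\ \le\ f_{j+1}(p)+2s\e\,.$$
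\end{lemma}

\begin{proof}
Let $p'=J_s(p)$, fix $z\in X$ and put $D=d(p',z)$. We must show that
$$D-F_j(z)/\e\le f_{j+1}(p)+2s\e\,.$$

If $F_j(z)-F_j(p')>\e D$, then
$$D-\frac{F_j(z)}\e<-\frac{F_j(p')}\e\le d(p,p')-\frac{F_j(p')}\e\le f_{j+1}(p)\,.$$

Otherwise, \eqref{resolvent} gives
$$D^2\le d(p,z)^2+2s\big(F_j(z)-F_j(p')\big)\le d(p,z)^2+2s\e D\,.$$
Thus $D(D-2s\e)\le d(p,z)^2$, which forces $D\le d(p,z)+2s\e$. We conclude because $d(p,z)-F_j(z)/\e\le f_{j+1}(p)$.
\end{proof}

\begin{lemma}\label{splitting}
Let $1\le j<m$. If $y$ is $\alpha$-critical for $F_{j+1}$, then it is $\beta$-critical both for $F_j$ and for $f_{j+1}$, where $\beta=\sqrt{\alpha^2+4\e}$.
\end{lemma}

\begin{proof}
Fix $w\neq y$ and $s>0$, and let $J_s$ be the resolvent of $F_j$. We shall use twice the inequality
\begin{equation}\label{square}
\frac{r^2}{2s}-\alpha r-2s\e\ \ge\ -\frac{s\beta^2}2\qquad(r\in\R).
\end{equation}

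\emph{The function $F_j$.} Let $p'=J_s(y)$ and $r=d(y,p')$. By the hypothesis and by Lemma \ref{descent},
$$F_j(p')=F_{j+1}(p')-f_{j+1}(p')\ \ge\ F_j(y)-\alpha r-2s\e\,.$$
The definition of $p'$ and \eqref{square} then give
$$F_j(w)+\frac{d(y,w)^2}{2s}\ \ge\ F_j(p')+\frac{r^2}{2s}\ \ge\ F_j(y)-\frac{s\beta^2}2\,.$$

\emph{The function $f_{j+1}$.} Now let $p'=J_s(w)$ and $r=d(y,p')$. Inequality \eqref{resolvent} with $p=w$ and $z=y$, and Lemma \ref{descent}, give
$$F_j(p')\le F_j(y)+\frac{d(y,w)^2-r^2}{2s}\,,\qquad f_{j+1}(p')\le f_{j+1}(w)+2s\e\,.$$
We add these two inequalities and use $F_{j+1}(p')\ge F_{j+1}(y)-\alpha r$. With \eqref{square} this yields
$$f_{j+1}(w)+\frac{d(y,w)^2}{2s}\ \ge\ f_{j+1}(y)+\frac{r^2}{2s}-\alpha r-2s\e\ \ge\ f_{j+1}(y)-\frac{s\beta^2}2\,.$$

In both cases the choice $s=d(y,w)/\beta$ gives the conclusion.
\end{proof}

A minimum point of $F_m$ is $0$-critical for $F_m$, and $\sigma^2=4m\e$. Applying Lemma \ref{splitting} for $j=m-1,\dots,1$ in turn, we obtain:

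\begin{corollary}\label{allcritical}
Every minimum point of $F_m$ is $\sigma$-critical for all the functions $f_j$ and $F_j$, $1\le j\le m$.
\end{corollary}

\subsection{Almost orthogonal directions}

We now fix a minimum point $y$ of $F_m$. For $1\le j<m$ we measure the size of the valley of $F_j$ at $y$ by
\begin{equation}\label{gap}
v_j\ =\ \sup_{z\in X}\Big(d(y,z)-\frac{F_j(z)-F_j(y)}{\e}\Big)\ =\ f_{j+1}(y)+\frac{F_j(y)}\e\,.
\end{equation}
Taking $z=y$ shows that $v_j\ge0$. We set
$$\rho\ =\ \frac{1}{2+\sigma/\e}\ \min_{1\le j<m}v_j\,.$$

\begin{prop}\label{smallvalley}
One has $\rho\le8N\delta$.
\end{prop}

We may assume that $\rho>0$. The next lemma finds in each valley a direction which does not point towards a prescribed point $b$.

\begin{lemma}\label{direction}
Let $1\le j<m$ and let $b\in X$ satisfy $d(y,b)\le\rho$. There is a point $z\in X$ such that
\begin{itemize}
\item[(a)] $d(y,z)\ge\rho$ and $F_j(z)-F_j(y)\le\e\, d(y,z)$;
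\item[(b)] $d(b,z)\ge d(y,z)-2\sigma\rho$;
\item[(c)] $d(w,z)-d(y,z)\le f_{j+1}(w)-f_{j+1}(y)+\sigma\rho$ for every $w\in X$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t=\sigma/3$ and let $b_t$ be the point of $[y,b]$ at distance $t\,d(y,b)$ from $y$. Choose $z$ which realizes the supremum defining $f_{j+1}(b_t)$ up to $\sigma t\rho$. As $y$ is $\sigma$-critical for $f_{j+1}$,
\begin{equation}\label{almost}
d(b_t,z)-\frac{F_j(z)}\e\ \ge\ f_{j+1}(b_t)-\sigma t\rho\ \ge\ f_{j+1}(y)-2\sigma t\rho\,.
\end{equation}
We also have $f_{j+1}(y)\ge d(y,z)-F_j(z)/\e$. Hence, by convexity of $d_z$,
$$-2\sigma t\rho\ \le\ d(b_t,z)-d(y,z)\ \le\ t\,\big(d(b,z)-d(y,z)\big)\,,$$
which is (b).

Since $d(y,b_t)\le t\rho$ and $(1+2\sigma)t\le\sigma$, inequality \eqref{almost} also gives
\begin{equation}\label{active}
d(y,z)-\frac{F_j(z)}\e\ \ge\ f_{j+1}(y)-\sigma\rho\,.
\end{equation}
Subtracting this from $d(w,z)-F_j(z)/\e\le f_{j+1}(w)$ proves (c).

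By \eqref{gap}, \eqref{active} and the definition of $\rho$,
$$d(y,z)-\frac{F_j(z)-F_j(y)}\e\ \ge\ v_j-\sigma\rho\ \ge\ \Big(1+\frac\sigma\e\Big)\rho\,.$$
The left-hand side is thus positive, which is the second half of (a). It is at most $(1+\sigma/\e)\,d(y,z)$, because $y$ is $\sigma$-critical for $F_j$. This gives the first half.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smallvalley}]
We construct by induction points $w_1,\dots,w_{m-1}$ at distance $\rho$ from $y$. Put $c_0=y$. For $j\ge1$, let $c_j$ and $r_j$ denote the circumcentre and the circumradius of $\{w_1,\dots,w_j\}$. Closed balls are convex, so $d(y,c_j)\le\rho$. At step $j$, apply Lemma \ref{direction} with $b=c_{j-1}$ to get a point $z_j$, and let $w_j$ be the point of $[y,z_j]$ at distance $\rho$ from $y$. We shall compare the diameter and the radius of $W=\{w_1,\dots,w_{m-1}\}$.

\smallskip
\emph{The diameter.} Let $i<j$. By (a) and the convexity of $F_j$,
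$$F_j(w_j)-F_j(y)\le\e\rho\,.$$
The function $f_{i+1}$ is one of the $j$ terms of $F_j$. By Corollary \ref{allcritical}, each of the other terms decreases by at most $\sigma\rho$ from $y$ to $w_j$. Therefore
$$f_{i+1}(w_j)-f_{i+1}(y)\le\big(\e+(j-1)\sigma\big)\rho\,.$$
Put $a=m\sigma=\frac1{5N}$ and $D=d(y,z_i)$. As $\e\le\sigma$, property (c) of $z_i$ gives $d(w_j,z_i)\le D+a\rho$. We apply \eqref{cat0} to the geodesic $[y,z_i]$ with $t=\rho/D$:
\begin{align*}
d(w_j,w_i)^2&\le(1-t)\rho^2+t(D+a\rho)^2-t(1-t)D^2\\
&=(2+2a-t+ta^2)\rho^2\ \le\ 2(1+a)\rho^2 .
\end{align*}
Condition $J(n,\delta)$ and the inequality between arithmetic and geometric means then yield
\begin{equation}\label{upper}
\rad(W)\ \le\ \rho\,\sqrt{(1+a)\Big(1-\frac1N\Big)}+\delta\ \le\ \rho\,\Big(1-\frac2{5N}\Big)+\delta\,.
\end{equation}

\smallskip
\emph{The radius.} Put $\rho'=(1-2\sigma)\rho$ and let $j\ge2$. By (b),
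$$d(c_{j-1},w_j)\ \ge\ d(c_{j-1},z_j)-\big(d(y,z_j)-\rho\big)\ \ge\ \rho'.$$
Hence $d(c_{j-1},c_j)\ge\rho'-r_j$. On the other hand, \eqref{circum} gives
$$r_j^2\ge r_{j-1}^2+d(c_{j-1},c_j)^2.$$
We claim that
\begin{equation}\label{radius}
r_{m-1}\ \ge\ \rho'\,\Big(1-\frac3{m+1}\Big)\,.
\end{equation}
This is clear if $r_{m-1}\ge\rho'$. Otherwise the numbers $e_j=1-r_j/\rho'$ lie in $]0,1]$, with $e_1=1$, and
$$e_j^2\ \le\ \frac{r_j^2-r_{j-1}^2}{\rho'^2}\ \le\ 2\,(e_{j-1}-e_j)\,.$$
So $e_{j-1}\ge e_j(1+e_j/2)$, and
$$\frac1{e_j}-\frac1{e_{j-1}}\ \ge\ \frac1{2+e_j}\ \ge\ \frac13\,.$$
Summing over $j$ gives $e_{m-1}\le3/(m+1)$, which is \eqref{radius}. As $2\sigma\le\frac1{60N}$ and $\frac3{m+1}\le\frac1{4N}$, we obtain
\begin{equation}\label{lower}
\rad(W)\ \ge\ \rho\,\Big(1-\frac4{15N}\Big)\,.
\end{equation}

Inequalities \eqref{upper} and \eqref{lower} together give $\frac{2}{15N}\,\rho\le\delta$, and thus $\rho\le8N\delta$.
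\end{proof}

\subsection{The Lipschitz estimate}

\begin{proof}[Proof of Proposition \ref{sharp}]
We have $2+\sigma/\e=2+2880N^3\le3000N^3$. By Proposition \ref{smallvalley}, there is thus an index $j<m$ such that $v_j\le24000N^4\delta$. Taking $z=y$ in \eqref{recursion} and using \eqref{gap}, we get
$$f_{j+1}(w)\ \ge\ d(y,w)-\frac{F_j(y)}\e\ =\ f_{j+1}(y)+d(y,w)-v_j\,.$$
The point $y$ is $\sigma$-critical for the $m-1$ other terms of $F_m$, and $m\sigma\le\frac12$. Hence $F_m(w)-F_m(y)\ge\frac12d(y,w)-v_j$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{centre}]
If $F_j=j\,d_x$, the supremum in \eqref{recursion} is attained at $z=x$, so that $f_{j+1}=d_x$. For $f=d_x$ we thus have $F_m=m\,d_x$, which proves (i). Every step of the construction commutes with isometries, which proves (ii). Property (iv) is part of Corollary \ref{allcritical}.

To prove (iii), let $F_j$ and $F'_j$ be the functions associated with $f$ and $f'$. By \eqref{recursion}, $\|F_{j+1}-F'_{j+1}\|\le(1+1/\e)\|F_j-F'_j\|$, and therefore
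$$\|F_m-F'_m\|\le(1+1/\e)^{m-1}\,\|f-f'\|\,.$$
Let $y=\cen(f)$ and $y'=\cen(f')$. Proposition \ref{sharp}, applied to $f$ and to $f'$, gives
\begin{align*}
d(y,y')-48000N^4\delta\ &\le\ \big(F_m(y')-F_m(y)\big)+\big(F'_m(y)-F'_m(y')\big)\\
&\le\ 2\,\|F_m-F'_m\|\,.
\end{align*}
Finally $48000\le15^4$ and $2\le1+1/\e\le(12N)^5$, so that $2(1+1/\e)^{m-1}\le(12N)^{5m}=C_n$.
\end{proof}

A first consequence is an analogue of the Steiner point of a Euclidean convex body.

\begin{corollary}\label{steiner}
Let $X$ be a Hadamard space of dimension at most $n$. One can choose a point $s(K)$ in each nonempty, bounded, closed, convex subset $K\subset X$, in such a way that $s$ commutes with isometries and is $C_n$-Lipschitz for the Hausdorff distance.
\end{corollary}

\begin{proof}
The function $d_K=d(\cdot,K)$ belongs to $\Conv(X)$, and $\|d_K-d_{K'}\|$ is the Hausdorff distance between $K$ and $K'$. Put $s(K)=\cen(d_K)$. This point lies in $K$ by Theorem \ref{centre} (iv), because no point outside $K$ is $\sigma$-critical for $d_K$.
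\end{proof}

\section{Extension and transplantation}\label{sec:transplant}

\emph{In this section a group $\Gamma$, possibly trivial, acts by isometries on a metric space $Y$ and on a Hadamard space $X$. The actions need not be proper, faithful or co-compact.}

\subsection{From coarsely Lipschitz relations to Lipschitz maps}

The three theorems of the introduction are special cases of the next one. Its point is that the additive constant $B$, however large, does not appear in (i).

\begin{theorem}\label{general}
Assume that $X$ satisfies $J(n,\delta)$, and put $\delta'=\big(15(n+1)\big)^4\delta$. Let $\mathcal R\subset Y\times X$ be a nonempty $\Gamma$-invariant subset and let $\lambda,B\ge0$ be such that
\begin{equation}\label{coarse}
d(x,x')\le\lambda\, d(y,y')+B\qquad\text{for all }(y,x),(y',x')\in\mathcal R\,.
\end{equation}
Then there is an equivariant map $\Phi:Y\to X$ such that
\begin{itemize}
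\item[(i)] $d\big(\Phi(p),\Phi(q)\big)\le C_n\lambda\, d(p,q)+\delta'$ for all $p,q\in Y$;
\item[(ii)] $d\big(\Phi(y),x\big)\le C_nB+\delta'$ for all $(y,x)\in\mathcal R$.
\end{itemize}
\end{theorem}

\begin{proof}
Following McShane's extension formula, we associate with each $p\in Y$ the function
$$h_p(w)=\sup_{(y',x')\in\mathcal R}\big(d(w,x')-\lambda\, d(p,y')\big)\,,\qquad w\in X.$$
Let $(y,x)\in\mathcal R$. The triangle inequality and \eqref{coarse} give
\begin{equation}\label{sandwich}
d_x-\lambda\, d(p,y)\ \le\ h_p\ \le\ d_x+\lambda\, d(p,y)+B\,.
\end{equation}
So $h_p$ is finite. Being a supremum of convex $1$-Lipschitz functions, it belongs to $\Conv(X)$. Moreover $\|h_p-h_q\|\le\lambda\, d(p,q)$, and $h_{\g p}=h_p\circ\g^{-1}$ because $\mathcal R$ is invariant.

We define $\Phi(p)=\cen(h_p)$. Equivariance and (i) follow from Theorem \ref{centre} (ii) and (iii). Taking $p=y$ in \eqref{sandwich} gives $\|h_y-d_x\|\le B$, so (ii) follows from Theorem \ref{centre} (i) and (iii).
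\end{proof}

In the three proofs below, Theorem \ref{CL} allows us to take $\delta=\delta'=0$.

\begin{proof}[Proof of Theorem \ref{intro:extension}]
Apply Theorem \ref{general} to the graph of $\varphi$, with $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:transplant}]
Fix $y\in Y$ and $x\in X$, and let $\mathcal R=\{(\g y,\g x):\g\in\Gamma\}$. By \eqref{defdil}, inequality \eqref{coarse} holds for some $B$. We conclude by Theorem \ref{general} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:displacement}]
The inequality $\ell(S)\le L^*(S)$ follows from the triangle inequality. Conversely, let $\Gamma$ be the group generated by $S$, and let $Y$ be $\Gamma$ endowed with the word metric. As $S$ is symmetric, an element of word length $k$ belongs to $S^k$. Hence $\Dil(Y,X)\le\ell(S)$.

Let $\lambda>\ell(S)$ and let $\Phi$ be given by Theorem \ref{intro:transplant}. The point $x=\Phi(e)$ verifies
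$$d(x,sx)=d\big(\Phi(e),\Phi(s)\big)\le C_n\lambda\qquad\text{for every }s\in S.$$
It remains to let $\lambda$ tend to $\ell(S)$.
\end{proof}

\begin{remark}\label{rank}
Suppose that all the asymptotic cones of $X$ have dimension at most $r$. By the second part of \cite[Theorem 1.3]{CL}, $X$ satisfies $J(r+1,\delta)$ for some $\delta$. The same proof then gives $L^*(S)\le C_{r+1}\,\ell(S)+\delta'$, where $\delta'$ depends on $X$ but not on $S$. At large scale the multiplicative constant thus depends only on the asymptotic rank.
\end{remark}

\subsection{Transplantation of Margulis' properties}

As in \cite{BCGS}, let $\Gamma_r(y)$ be the subgroup generated by the elements which move $y$ by at most $r$. Let $\Marg_\Gamma(Y)$ be the supremum of the numbers $r$ such that $\Gamma_r(y)$ is virtually nilpotent for every $y\in Y$, or $0$ if there is no such $r$.

\begin{corollary}\label{margulis}
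Assume that $X$ has dimension at most $n$.
\begin{itemize}
\item[(i)] For every $\lambda>\Dil(Y,X)$ and every $y\in Y$, there is a point $x\in X$ such that $d(x,\g x)\le C_n\lambda\, d(y,\g y)$ for all $\g\in\Gamma$. Consequently
$$\Marg_\Gamma(Y)\ \ge\ \frac{\Marg_\Gamma(X)}{C_n\lambda}\,.$$
\item[(ii)] A finite symmetric set $S\subset\Gamma$ whose action on $X$ verifies $\ell(S)<\Marg_\Gamma(X)/C_n$ generates a virtually nilpotent subgroup.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), take $x=\Phi(y)$ with $\Phi$ given by Theorem \ref{intro:transplant}; then $\Gamma_r(y)\subset\Gamma_{C_n\lambda r}(x)$. For (ii), Theorem \ref{intro:displacement} gives $S\subset\Gamma_r(x)$ for some $x$ and some $r<\Marg_\Gamma(X)$.
\end{proof}

Thus every Margulis Lemma valid on $X$, such as the classical one or that of \cite[Section 5]{BCGS}, has a version whose hypothesis concerns only the long words in the generators.

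\section{Applications to manifolds}\label{sec:applications}

\subsection{Lengths and volumes}

Let $f:(M',g)\to(M,g_0)$ be a continuous map between closed connected Riemannian $n$-manifolds. The group $\pi_1(M')$ acts on the universal cover $\widetilde M'$, and on $\widetilde M$ through $f_*$. We write $\Dil(f)=\Dil(\widetilde M',\widetilde M)$.

\begin{theorem}\label{volume}
Assume that $g_0$ has nonpositive curvature.
\begin{itemize}
\item[(i)] For every $\lambda>\Dil(f)$, the map $f$ is homotopic to a $C_n\lambda$-Lipschitz map. If the manifolds are oriented, then
$$|\deg f|\,\Vol(M,g_0)\ \le\ \big(C_n\Dil(f)\big)^n\,\Vol(M',g)\,.$$
\item[(ii)] Assume that $g_0$ has negative curvature and that, for every closed rectifiable curve $c$ of $M'$, the curve $f\circ c$ is freely homotopic to a curve of length at most $\lambda\cdot\operatorname{length}(c)$. Then $\Dil(f)\le\lambda$.
\end{itemize}
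\end{theorem}

\begin{proof}[Proof of (i)]
Theorem \ref{intro:transplant} gives an equivariant $C_n\lambda$-Lipschitz map $\widetilde M'\to\widetilde M$. It descends to a map $M'\to M$, which is homotopic to $f$ along geodesics. Its Jacobian is at most $(C_n\lambda)^n$ almost everywhere, and the inequality follows from the area formula.
\end{proof}

\begin{proof}[Proof of (ii)]
We use the following identity, due to Oreg\'on-Reyes \cite{OR}; see also \cite[Theorem 1.2]{BF}. For every finite set $S$ of isometries of a geodesic Gromov-hyperbolic space,
\begin{equation}\label{BW}
\ell(S)=\sup_{k\ge1}\ \frac1k\ \max_{\g\in S^k}\ \ell(\{\g\})\,.
\end{equation}
It applies to $\widetilde M$, since $M$ is closed and negatively curved.

Fix $y\in\widetilde M'$ and $x\in\widetilde M$. Let $D=\diam(M',g)$, let $R>2D$, and let $S_R$ be the finite set of elements of $\pi_1(M')$ which move $y$ by at most $R$. The hypothesis gives $\ell(\{f_*\g\})\le\lambda\, d(y,\g y)\le\lambda kR$ for every $\g\in S_R^k$. By \eqref{BW}, $\ell(f_*S_R)\le\lambda R$.

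Given $\g\in\pi_1(M')$, cut a minimizing geodesic from $y$ to $\g y$ into $k$ arcs of length at most $R-2D$, with
$$k\le1+\frac{d(y,\g y)}{R-2D}\,.$$
Each subdivision point is within distance $D$ of the orbit of $y$, so $\g\in S_R^k$. For each $\eta>0$ there is therefore a constant $B$, independent of $\g$, such that $d(x,f_*(\g)x)\le(\lambda R+\eta)k+B$. Hence $\Dil(f)\le\lambda R/(R-2D)$, and we let $R\to+\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:volume}]
Apply Theorem \ref{volume} to the identity $(M,g)\to(M,g_0)$. For every $\lambda>1$, it is homotopic to a $C_n\lambda$-Lipschitz map. This map has degree $1$ modulo $2$, so it is onto. Hence $\Vol(M,g_0)\le(C_n\lambda)^n\Vol(M,g)$.
\end{proof}

\subsection{Fillings}

Domains of Hadamard manifolds are minimal fillings in the sense of Gromov \cite{Gr}, up to a dimensional factor.

\begin{corollary}\label{filling}
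Let $\Omega$ be a compact domain with smooth boundary in a Hadamard manifold $X$ of dimension $n\ge2$. Let $V$ be a compact connected Riemannian $n$-manifold with $\partial V=\partial\Omega$, such that $d_V(p,q)\ge d_X(p,q)$ for all boundary points $p,q$. Then $\Vol(V)\ge C_n^{-n}\Vol(\Omega)$.
\end{corollary}

\begin{proof}
By Theorem \ref{intro:extension}, the inclusion $\partial V\to X$ extends to a $C_n$-Lipschitz map $\Phi:V\to X$. If $x$ is an interior point of $\Omega$, the class of $\partial\Omega$ is nonzero in $H_{n-1}(X\setminus\{x\};\Z/2\Z)$, so $x\in\Phi(V)$. Therefore $\Vol(\Omega)\le\Vol(\Phi(V))\le C_n^n\Vol(V)$.
\end{proof}

\section{Examples and counter-examples}\label{sec:examples}

We first show that the constant of Theorem \ref{intro:extension} must grow with the dimension. This is a combination of known results, and it completes the proof of Corollary \ref{intro:characterization}.

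\begin{prop}\label{converse}
Let $X$ be a Hadamard space. Assume that every $\lambda$-Lipschitz map from a subset of a metric space into $X$ has a $K\lambda$-Lipschitz extension. Then the dimension of $X$ is at most $\pi K^2/2$.
\end{prop}

\begin{proof}
Suppose that the dimension of $X$ is at least $k\ge1$. By \cite[Theorem 7.1]{Kl}, some ultralimit $X_\omega$ of pointed rescaled copies of $X$ contains an isometric copy of $\R^k$. Embed $\R^k$ linearly and isometrically in the Banach space $E=C(\mathbb S^{k-1})$.

Let $Z\subset E$ be a finite set containing $0$, and let $A=Z\cap\R^k$. The inclusion $A\to X_\omega$ is a limit of $(1+o(1))$-Lipschitz maps into the rescaled copies of $X$. We extend these maps to $Z$, pass to the ultralimit and project onto $\R^k$. This gives a $K$-Lipschitz map $Z\to\R^k$ which is the identity on $A$. Letting $Z$ grow and using Tychonoff's theorem, we obtain a $K$-Lipschitz retraction $E\to\R^k$.

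By a theorem of Lindenstrauss \cite{Li}, there is then a linear projection $E\to\R^k$ of norm at most $K$. Every such projection has norm at least $\sqrt{2k/\pi}$, see \cite{Gru,Ru}.
\end{proof}

Theorem \ref{intro:displacement} also fails in infinite dimension. There are finitely generated groups of isometries of Hilbert space with $\ell(S)=0<L^*(S)$; see \cite{CTV} and the introduction of \cite{BF}.

\begin{exa}\label{kondo}
Kondo \cite{Ko} considers the Euclidean cones over suitably rescaled expander graphs of large girth. They are Hadamard spaces of dimension $2$, in which the graphs embed with bounded distortion. Gluing these cones at their vertices gives a Hadamard space of dimension $2$ which contains a sequence of expanders, and hence has infinite Nagata dimension. By Theorem \ref{intro:extension}, it is nevertheless an absolute Lipschitz retract.
\end{exa}

\begin{remark}
Let us indicate the limits of these results. The best constant in Theorem \ref{intro:extension} lies between $\sqrt{2n/\pi}$ and $C_n$, and we do not know whether it is polynomial in $n$. In particular, Corollaries \ref{intro:volume} and \ref{filling} do not give the conjectured constant $1$. The symmetry of $S$ is used in the proof of Theorem \ref{intro:displacement}. Finally, that theorem provides words which escape at a definite speed but does not count them, so it gives no lower bound on the entropy.
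\end{remark}

\end{document}
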